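\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Assumption}{Assumption}
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Random walks in environments with an $L^2$ gap]{Random walks in dynamic random environments with an $L^2$ gap: beyond the perturbative regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

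\begin{abstract}
We study continuous--time random walks on $\Z^d$ driven by a stationary Markovian environment that relaxes exponentially fast in $L^2$. Avena, Blondel and Faggionato proved a law of large numbers and an annealed invariance principle when the walk is a small perturbation of a reference walk preserving the equilibrium measure. We remove both the reference walk and the smallness condition. In every dimension, for rates of arbitrary size and without ellipticity, the environment seen by the walker mixes exponentially fast towards a measure equivalent to the equilibrium one. The walk satisfies a law of large numbers with an analytic velocity, and an invariance principle that is non--degenerate exactly when the jumps span $\R^d$. Under a weak spatial decorrelation condition, which cannot be dropped, the invariance principle holds in almost every environment. This covers all finite--range walks on the East model and on the other kinetically constrained models with positive spectral gap. The main tool is a uniform $L^q$ bound obtained by smoothing the position of the walker.
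\end{abstract}

\maketitle

\section{Introduction}

A random walk whose rates are read from an evolving environment is expected to be diffusive when the environment forgets its past quickly. The difficulty is that the walker may seek out, and then follow, the rare regions where the environment is slow. Most general theorems exclude such regions through a mixing condition that is uniform over the past. This is the case for cone mixing \cite{AdHR}, for the coupling condition of \cite{RV} and for path--cone mixing \cite{BV1,BV2}. Quenched central limit theorems are known for environments that are independent in time \cite{RAS}, for weak interaction with a strongly mixing Markovian environment \cite{DKL}, and for independent Markov chains at the sites \cite{DL}.

The Poincar\'e inequality is a natural mixing condition without such uniformity. It holds for many kinetically constrained models \cite{CMRT}, although these have configurations that never move. Walks in such environments were treated by Komorowski and Olla \cite{KO} and by Avena, Blondel and Faggionato \cite{ABF}, whose paper is our starting point. There one needs a reference walk for which the equilibrium measure $\mu$ is invariant for the environment seen by the walker. The generator must then differ from the reference one by an operator whose norm is smaller than the Poincar\'e constant. Under these conditions \cite{ABF} obtains an invariant density, a law of large numbers and an annealed invariance principle. Non--degeneracy is proved there under reversibility and a further smallness condition.

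Outside the perturbative regime, the best results we know that apply to all environments with a gap are laws of large numbers in dimension one. Blondel, Hil\'ario and Teixeira \cite{BHT} treat nearest--neighbour walks, using the fact that trajectories cannot cross, and Allasia \cite{All} extends this to finite--range jumps. Their mixing condition also allows environments without a gap, which we do not treat. Fluctuations are left as an open question in \cite{BHT}.

In this work we show that exponential $L^2$ mixing suffices by itself, in every dimension and for rates of any size. We prove:
\begin{itemize}
\item exponential convergence in every $L^p(\mu)$, $1<p<\infty$, of the environment seen by the walker, with a strictly positive invariant density (Theorem \ref{th:mix});
\item a law of large numbers under a first moment condition, with exponential deviation bounds under an exponential moment, and analytic dependence of the velocity on the rates (Theorem \ref{th:lln});
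\item an invariance principle under a second moment condition, with an exact description of the kernel of the diffusion matrix (Theorem \ref{th:clt}).
\end{itemize}
We also prove an almost sure quenched invariance principle (Theorem \ref{th:quenched}). This needs some spatial decorrelation. For local rates, the finite speed of propagation defined in \cite{ABF} is enough, with no rate of decay.

The proofs rest on one observation. The jump part of the generator is a discrete divergence in the position of the walker. If the position is blurred by an independent variable spread over a scale $\ell$, the jump part becomes small as $\ell\to\infty$, while the dynamics of the environment is unchanged. Since probability densities are nonnegative, undoing the blurring costs only a constant factor. This gives a Doeblin--Fortet (Lasota--Yorke) inequality for arbitrary rates (Theorem \ref{th:key}).

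Several other ingredients are borrowed. We use the Dyson--Phillips expansion as in \cite{ABF}. The passage to exponential mixing follows the proof of Harris' theorem by Hairer and Mattingly \cite{HM}. The ergodicity argument is Kozlov's \cite{Koz}, and the martingale approximation is Gordin's. The reduction of the quenched theorem to a bound on the quenched mean, estimated with two walks in one environment, is the scheme of Rassoul-Agha and Sepp\"al\"ainen \cite{RAS}. We implement it with a theorem of Cuny and Merlev\`ede \cite{CM}. In the appendix we use an argument of Bradley \cite{Br}.

\medskip
\noindent{\bf Outline of the paper.} Section \ref{s:main} contains the model, examples and main results. The general $L^q$ bound is stated in Section \ref{s:general} and proved in Section \ref{s:key}. Theorems \ref{th:mix}--\ref{th:quenched} are proved in Sections \ref{s:mix}--\ref{s:quenched}. Appendix \ref{s:app} verifies the spatial condition in the main cases.

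\section{Random walks in dynamic random environment}\label{s:main}

\subsection{Processes and assumptions}
Let $\Omega=\mathcal S^{\Z^d}$ with $\mathcal S$ a Polish space, and let $\tau_x\eta(y)=\eta(x+y)$. Translations act on trajectories in the obvious way, and on functions by $\tau_xf=f\circ\tau_x$. We write $|\cdot|$ for the Euclidean norm and $B(R)=\{x\in\Z^d:|x|\le R\}$.

\begin{Assumption}\label{a:inv}
The environment $\omega=(\sigma_t)_{t\ge0}$ is a stationary Markov process on $\Omega$ with c\`adl\`ag paths. Its law $\bP$ is invariant under every $\tau_x$.
\end{Assumption}

Let $\mu$ be the law of $\sigma_0$, $\bE$ the expectation for $\bP$, and $\theta_t$ the time shift. We write $\|\cdot\|_p$ for the norm of $L^p(\mu)$ or $L^p(\bP)$. The semigroup defined by $S(t)f(\sigma_0)=\bE[f(\sigma_t)\,|\,\sigma_0]$ commutes with translations and is strongly continuous on $L^p(\mu)$ for $p<\infty$. Its generator is $L_{\rm env}$.

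\begin{Assumption}\label{a:gap}
There are $K,\gamma>0$ such that $\|S(t)f-\mu(f)\|_2\le Ke^{-\gamma t}\|f\|_2$ for all $t\ge0$ and $f\in L^2(\mu)$.
\end{Assumption}

The case $K=1$ is the Poincar\'e inequality assumed in \cite{ABF}. Reversibility is not required.

\begin{Assumption}\label{a:rates}
The rates $r(y,\cdot):\Omega\to[0,\infty)$, $y\in\Z^d$, are measurable and $r(0,\cdot)=0$. Setting $\lambda_y:=\sup_\eta r(y,\eta)$, we have $\lambda:=\sum_y\lambda_y<\infty$.
\end{Assumption}

Put $m_n:=\sum_y|y|^n\lambda_y$. The walk $X$ starts at $0$ and, at time $t$, jumps from $x$ to $x+y$ at rate $r(y,\tau_x\sigma_t)$. We construct it from a Poisson process on $(0,\infty)\times\Z^d\times[0,1]$ with intensity $dt\otimes\lambda_y\otimes dw$, independent of $\omega$. At a point $(t,y,w)$, a walker at $x$ jumps to $x+y$ if $w\lambda_y<r(y,\tau_x\sigma_t)$. Let $\Lambda_t$ be the sum of $|y|$ over the points with time at most $t$. Then $|X_t-X_s|\le\Lambda_t-\Lambda_s$ for $s\le t$, and
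\[
E\Lambda_t=m_1t,\qquad E\Lambda_t^2=m_2t+m_1^2t^2.
\]
The filtration generated by the environment and the Poisson points is $(\cF_t)$.

We write $P^\omega$ for the \emph{quenched} law, with $\omega$ fixed. We write $P_\rho$ for the joint (\emph{annealed}) law when $\sigma_0$ has distribution $\rho\ll\mu$, and $P_\eta$ for the joint law given $\sigma_0=\eta$. The corresponding expectations are $E^\omega,E_\rho,E_\eta$.

The environment seen by the walker is $\eta_t:=\tau_{X_t}\sigma_t$. Since $X_t$ takes countably many values, the law of $\eta_t$ under $P_\mu$ is absolutely continuous with respect to $\mu$. The process $(\eta_t)$ is Markov, with semigroup $T(t)f(\eta)=E_\eta f(\eta_t)$. Conditioning on the Poisson times gives the Dyson--Phillips series for $T(t)$, as in Section \ref{s:key}. So $T(t)$ is the strongly continuous semigroup on $L^p(\mu)$, $p<\infty$, generated by
\[
L=L_{\rm env}+\sum_yr(y,\cdot)(\tau_y-I),
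\]
where the sum is a bounded operator.

The last assumption is used only for the quenched theorem. Let $\cG_u$ be the $\sigma$--algebra generated by the variables $r(y,\tau_x\sigma_t)$ with $|x|,|y|,t\le u$.

\begin{Assumption}\label{a:space}
There is $A<\infty$ such that, for all $u\ge2$ and all $\cG_u$--measurable $F$ with $|F|\le1$,
\[
\#\{z\in\Z^d:\ |\Cov_{\bP}(F,\tau_zF)|>1/u\}\le u^A.
\]
\end{Assumption}

We call the rates \emph{local} if, for some $R$, each $r(y,\cdot)$ depends only on the sites of $B(R|y|)$. Following \cite{ABF}, the environment has \emph{finite speed of propagation} if there are a constant $C_0$ and a function $\alpha(u)\downarrow0$ such that
\begin{equation}\label{fsp}
|\Cov_{\bP}(F,G)|\le\alpha(\operatorname{dist}(I,I'))
\end{equation}
whenever $|F|,|G|\le1$ depend on the environment in $I\times[0,t]$ and $I'\times[0,t]$ respectively, for finite sets $I,I'\subset\Z^d$ at distance at least $C_0t$.

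\begin{Lemma}\label{l:space}
Under Assumptions \ref{a:inv}--\ref{a:rates}, each of the following implies Assumption \ref{a:space}.
\begin{itemize}
\item[(a)] There are $c,C>0$ such that $|\Cov_{\bP}(F,\tau_zF)|\le Cu^C|z|^{-c}$ for all $z\ne0$ and all $u,F$ as above.
\item[(b)] The rates are local, and the environment is an interacting particle system with $\mathcal S$ finite and bounded finite--range rates.
\item[(c)] The rates are local, and the environment has finite speed of propagation, with an arbitrary $\alpha$.
\end{itemize}
\end{Lemma}

The proof is in Appendix \ref{s:app}.

\subsection{Some examples}\label{s:examples}
The East model, and the FA--$j$f models on $\Z^d$ with $j\le d$, have a positive spectral gap at every density in $(0,1)$ \cite{CMRT}. By Lemma \ref{l:space}(b), Assumptions \ref{a:inv}--\ref{a:space} hold for every walk with bounded local rates and finitely many possible jumps on these models. One instance is the driven probe with rates
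\[
r(\pm e_i,\eta)=c_i^\pm(1-\eta(0))(1-\eta(\pm e_i)),
\]
where the constants $c_i^\pm>0$, and hence the field, are arbitrary. Another is the walk of \cite{ABF2}, with $r(\pm1,\eta)=\frac12\pm\e(2\eta(0)-1)$, on the whole range $|\e|\le\frac12$.

The next example shows that a quenched theorem needs some spatial hypothesis. Let $d=1$ and $\sigma_t(x)=s_t$ for all $x$, where $s_t\in\{-1,1\}$ is stationary and flips at rate one. Take $r(\pm1,\eta)=\one\{\eta(0)=\pm1\}$. Assumptions \ref{a:inv}--\ref{a:rates} hold and the velocity is zero. Under $P^\omega$, the variable $X_t$ has mean $\int_0^ts_u\,du$ and variance $t$. By the law of the iterated logarithm, $X_t/\sqrt t$ is not tight under $P^\omega$, for almost every $\omega$.

\subsection{Main results}
Assumptions \ref{a:inv}--\ref{a:rates} are in force from now on. Constants $c,C$ may depend on the environment and on the rates, and may change from line to line.

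\begin{Theorem}[Stationary state and exponential mixing]\label{th:mix}\
\begin{itemize}
\item[(i)] The process $(\eta_t)$ has a unique invariant distribution $\nu\ll\mu$. Its density $h$ is positive $\mu$--a.s.\ and belongs to $L^p(\mu)$ for all $p<\infty$. If $m_1<\infty$, then $\|h\|_p\le Cp^d$ for all $p\ge1$.
\item[(ii)] For every $p\in(1,\infty)$ there are $C_p,\kappa_p>0$ such that
\begin{equation}\label{mix}
\|T(t)f-\nu(f)\|_p\le C_pe^{-\kappa_pt}\|f\|_p,\qquad t\ge0,\ f\in L^p(\mu).
\end{equation}
In particular $\nu$ is ergodic. For every initial distribution $\rho\ll\mu$, the law of $\eta_t$ converges to $\nu$ in total variation.
\end{itemize}
\end{Theorem}

\begin{Corollary}[The stationary state far from the walker]\label{c:far}
Let $f$ be bounded and local. If $\Cov_\mu(f',\tau_xf)\to0$ as $|x|\to\infty$ for all bounded local $f'$, then $\nu(\tau_xf)\to\mu(f)$. If the rates are local, $\lambda_y=0$ for large $|y|$, and \eqref{fsp} holds with $\alpha(u)\le Ce^{-cu}$, then the convergence is exponentially fast in $|x|$.
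\end{Corollary}

\begin{Theorem}[Asymptotic velocity]\label{th:lln}
Let $m_1<\infty$. Put $j:=\sum_yy\,r(y,\cdot)$ and $v:=\nu(j)$.
\begin{itemize}
\item[(i)] $X_t/t\to v$ holds $P_\mu$--a.s.
\item[(ii)] If $\sum_ye^{\delta|y|}\lambda_y<\infty$ for some $\delta>0$, then
\[
P_\mu(|X_n-nv|\ge\e n)\le Ce^{-c\e^2n},\qquad n\ge1,\ 0<\e\le1.
\]
\item[(iii)] Let $r_\e=r+\e\hat r$, with $\hat r$ measurable, $\hat r(0,\cdot)=0$ and $\sum_y|y|\sup|\hat r(y,\cdot)|<\infty$. The velocity $v(\e)$ is real analytic on the whole interval of values of $\e$ for which $r_\e\ge0$.
\end{itemize}
\end{Theorem}

\begin{Theorem}[Invariance principle]\label{th:clt}
Let $m_2<\infty$. There is a deterministic matrix $D$ such that, for $\mu$--a.e.\ $\eta$, the process
\begin{equation}\label{resc}
\Big(\frac{X_{nt}-ntv}{\sqrt n}\Big)_{t\ge0}
\end{equation}
converges in law under $P_\eta$, in the Skorokhod topology, to a Brownian motion with covariance $D$. The same then holds under $P_\rho$ for every $\rho\ll\mu$. Moreover,
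\begin{equation}\label{ker}
\ker D=\{y\in\Z^d:\ \mu(r(y,\cdot))>0\}^\perp.
\end{equation}
\end{Theorem}

\begin{Theorem}[Quenched invariance principle]\label{th:quenched}
Let $m_2<\infty$ and let Assumption \ref{a:space} hold. For $\bP$--a.e.\ $\omega$, the process \eqref{resc} converges in law under $P^\omega$ to a Brownian motion with covariance $D$.
\end{Theorem}

\begin{Remark}
The moment conditions in Theorems \ref{th:lln}(i), \ref{th:clt} and \ref{th:quenched} are needed already when the rates do not depend on the environment. The perturbed walk of \cite{ABF} satisfies Assumptions \ref{a:inv}--\ref{a:rates}, so our results apply to it. In the perturbative regime the explicit constants of \cite{ABF} are better than ours, and we have not tried to optimize $\kappa_p$.
\end{Remark}

\section{An $L^q$ bound for jump processes driven by a Markov process}\label{s:general}

We need the main estimate both for one walk and for a pair of walks, so we state it in general form. Translation invariance plays no role here.

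Let $Y$ be a process on $\Z^k$ that starts at $0$ and jumps from $x$ to $x+y$ at rate $\tilde r(x,y,\sigma_t)$. Assume that $\tilde r$ is measurable and that $0\le\tilde r(x,y,\eta)\le\lambda_y$, where $\lambda=\sum_{y\in\Z^k}\lambda_y<\infty$. For $f\in L^1(\mu)$, define $f_t(x)\in L^1(\mu)$ by
\[
\mu\big(f_t(x)\,G\big)=E_\mu\big[f(\sigma_0)\,G(\sigma_t)\,\one\{Y_t=x\}\big],\qquad G\in L^\infty(\mu).
\]
If $f$ is a probability density, $f_t$ is the joint density of $(\sigma_t,Y_t)$ when $\sigma_0$ has law $f\mu$.

Fix $q\in(1,\infty)$. Let $S^*(t)$ be the adjoint semigroup and let $\Pi f=\mu(f)$. The operator $S^*(t)-\Pi$ has norm at most $2$ on $L^1$ and on $L^\infty$. By Assumption \ref{a:gap} and the Riesz--Thorin theorem,
\begin{equation}\label{RT}
\|S^*(t)-\Pi\|_{q\to q}\le K_1e^{-at},\qquad K_1:=K\vee2,\quad a:=2\gamma\min\big(\tfrac1q,1-\tfrac1q\big).
\end{equation}
For $\ell\ge1$ put
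\[
\Gamma_\ell:=\sum_{x\in\Z^k}e^{-|x|/\ell},\qquad \delta_\ell:=\sum_{y\in\Z^k}\lambda_y\min\big(2,e^{|y|/\ell}-1\big).
\]
By dominated convergence, $\delta_\ell\to0$ as $\ell\to\infty$.

\begin{Theorem}[Uniform bound on the joint density]\label{th:key}
Choose $\ell$ so that $K_1\delta_\ell\le a/2$. For all nonnegative $f\in L^q(\mu)$ and all $t\ge0$,
\begin{equation}\label{key}
\sum_{x\in\Z^k}\|f_t(x)\|_q\le\Gamma_\ell\big(2\|f\|_1+K_1e^{-at/2}\|f\|_q\big).
\end{equation}
\end{Theorem}

By H\"older's inequality, if $\sigma_0$ has a density in $L^q(\mu)$ and $1/p+1/q=1$, then
\begin{equation}\label{decouple}
\sup_{t\ge0}E\,|F(\sigma_t,Y_t)|\le C\sup_x\|F(\cdot,x)\|_p
\end{equation}
for every measurable $F$, with $C$ independent of $F$.

\section{Proof of Theorem \ref{th:key}}\label{s:key}

Let $\mathcal E=\ell^1(\Z^k;L^q(\mu))$, with norm $\nn{\psi}=\sum_x\|\psi(x)\|_q$. The operators $S^*(t)$ and $\Pi$ act on each coordinate, and $S^*(t)$ is strongly continuous on $\mathcal E$. Define the bounded operator
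\[
Q\psi(x)=\sum_y\big[\tilde r(x-y,y,\cdot)\psi(x-y)-\tilde r(x,y,\cdot)\psi(x)\big].
\]
Construct $Y$ from a Poisson process as before; we may assume $\lambda>0$. Between Poisson times the joint density evolves by $S^*$, and at each Poisson time it is transformed by $I+Q/\lambda$. Averaging over these times gives
\[
f_t=e^{-\lambda t}\sum_{n\ge0}\int_{0<t_1<\dots<t_n<t}S^*(t-t_n)(\lambda+Q)\cdots(\lambda+Q)S^*(t_1)f_0\,dt_1\cdots dt_n,
\]
where $f_0(x)=f\one\{x=0\}$. This is the Dyson--Phillips series of the semigroup generated by $(L_{\rm env}^*-\lambda)+(\lambda+Q)$; see \cite[Chapter III.1]{EN}. Hence $t\mapsto f_t$ is continuous in $\mathcal E$, and
\begin{equation}\label{duhamel}
f_t=S^*(t)f_0+\int_0^tS^*(t-s)\,Qf_s\,ds.
\end{equation}

Let $\varphi(x)=e^{-|x|/\ell}/\Gamma_\ell$, a probability distribution on $\Z^k$. Convolution with $\varphi$ in the variable $x$ commutes with $S^*(t)$ and with $\Pi$.

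\begin{Lemma}\label{l:smooth}
If $\psi\in\mathcal E$ is nonnegative, then $\nn{\varphi*Q\psi}\le\delta_\ell\,\nn{\varphi*\psi}$ and $\nn{\psi}\le\Gamma_\ell\,\nn{\varphi*\psi}$.
\end{Lemma}

\begin{proof}
Summation by parts gives
\[
\varphi*Q\psi(x)=\sum_y\sum_z\big[\varphi(x-z-y)-\varphi(x-z)\big]\,\tilde r(z,y,\cdot)\,\psi(z).
\]
We have $|\varphi(x-z-y)-\varphi(x-z)|\le(e^{|y|/\ell}-1)\varphi(x-z)$. Since $\psi\ge0$, the term indexed by $y$ is pointwise bounded in modulus by
\[
\lambda_y(e^{|y|/\ell}-1)\,\varphi*\psi(x).
\]
It is also bounded by $\lambda_y[\varphi*\psi(x-y)+\varphi*\psi(x)]$. Take norms and use the better bound for each $y$. The second claim follows from $0\le\varphi(0)\psi\le\varphi*\psi$.
\end{proof}

Set $N(t)=\nn{\varphi*f_t}$, so that $N(0)=\|f\|_q$. Since $f_t\ge0$ and mass is conserved, $\nn{\Pi(\varphi*f_t)}=\|f\|_1$. Convolve \eqref{duhamel} with $\varphi$ and apply $I-\Pi$, noting that $(I-\Pi)S^*(t)=S^*(t)-\Pi$. By \eqref{RT}, Lemma \ref{l:smooth} and the choice of $\ell$,
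\[
N(t)\le\|f\|_1+K_1e^{-at}\|f\|_q+\frac a2\int_0^te^{-a(t-s)}N(s)\,ds.
\]
The function $2\|f\|_1+K_1e^{-at/2}\|f\|_q$ satisfies the reverse inequality. By Gronwall's lemma it bounds $N(t)$. The second claim of Lemma \ref{l:smooth} now gives \eqref{key}. \qed

\section{Proof of Theorem \ref{th:mix} and Corollary \ref{c:far}}\label{s:mix}

\subsection{Contraction of densities}
Fix $q\in(1,\infty)$ and take $Y=X$. The adjoint semigroup is given by $T^*(t)f=\sum_x\tau_{-x}f_t(x)$. It preserves positivity and integrals, so it is a contraction of $L^1(\mu)$. Translations are isometries of $L^q(\mu)$, and $|T^*(t)f|\le T^*(t)|f|$. Thus Theorem \ref{th:key} yields, with $H:=K_1\Gamma_\ell$,
\begin{equation}\label{LY}
\|T^*(t)f\|_q\le H\|f\|_1+He^{-at/2}\|f\|_q,\qquad f\in L^q(\mu).
\end{equation}
With probability $e^{-\lambda t}$, independently of the environment, there is no Poisson point up to time $t$. Therefore
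\begin{equation}\label{minor}
T^*(t)f\ge e^{-\lambda t}S^*(t)f,\qquad f\ge0.
\end{equation}

Choose $t_0>0$ with $2HK_1e^{-at_0}+He^{-at_0/2}\le\frac12$, and put $\vartheta=e^{-\lambda t_0}$. The operator $T^*(t_0)-\vartheta S^*(t_0)$ preserves positivity and multiplies integrals by $1-\vartheta$. So its norm on $L^1(\mu)$ is $1-\vartheta$. If $\mu(f)=0$, then \eqref{RT} gives
\begin{equation}\label{doeblin}
\|T^*(t_0)f\|_1\le(1-\vartheta)\|f\|_1+\vartheta K_1e^{-at_0}\|f\|_q.
\end{equation}
Consider the equivalent norm $\|f\|_*=\|f\|_1+\frac{\vartheta}{2H}\|f\|_q$ on $L^q(\mu)$. Combining \eqref{LY} and \eqref{doeblin}, we find for $\mu(f)=0$
\[
\|T^*(t_0)f\|_*\le\Big(1-\frac\vartheta2\Big)\|f\|_1+\frac12\cdot\frac{\vartheta}{2H}\|f\|_q\le\Big(1-\frac\vartheta2\Big)\|f\|_*.
\]
We iterate this bound and use \eqref{LY} for the remaining time. For some $\kappa>0$,
\begin{equation}\label{contr}
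\|T^*(t)f\|_q\le Ce^{-\kappa t}\|f\|_q\qquad\text{whenever }\mu(f)=0.
\end{equation}

\subsection{Conclusion of the proof of Theorem \ref{th:mix}}
The functions $T^*(s)1-1$ have mean zero and are bounded in $L^q$ uniformly in $s$, by \eqref{LY}. Applying \eqref{contr} to them shows that $T^*(t)1$ is Cauchy in $L^q$ as $t\to\infty$. Its limit $h$ is an invariant probability density and does not depend on $q$. Applying \eqref{contr} to $f-\mu(f)h$ gives
\[
\|T^*(t)f-\mu(f)h\|_q\le Ce^{-\kappa t}\|f\|_q,
\]
which is the dual of \eqref{mix}. Since $L^q$ is dense in $L^1$, we get $T^*(t)f\to\mu(f)h$ in $L^1$ for all $f\in L^1(\mu)$. This proves convergence in total variation and uniqueness.

Let $O=\{h=0\}$. By \eqref{minor}, $h\ge e^{-\lambda t}S^*(t)h$, so $\mu(\one_OS^*(t)h)=0$ for all $t$. This quantity tends to $\mu(O)$ as $t\to\infty$. Hence $h>0$ a.s.

Finally, \eqref{key} gives $\|h\|_q\le2\Gamma_\ell\le C\ell^d$. If $m_1<\infty$, then $\delta_\ell\le2m_1/\ell$. For $q\ge2$ we have $a=2\gamma/q$, so we can take $\ell=1+2K_1m_1q/\gamma$. This gives $\|h\|_q\le Cq^d$. \qed

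\subsection{Proof of Corollary \ref{c:far}}
For the first claim, approximate $h$ in $L^1(\mu)$ by bounded local functions, as in \cite{ABF}.

For the second, assume $\mu(f)=0$ and $|f|\le1$. Take $t=\delta|x|$ with $\delta>0$ small, so that the probability of $\Lambda_t>|x|/4$ is at most $Ce^{-c|x|}$. By \eqref{mix},
\[
\nu(\tau_xf)=\sum_{|z|\le|x|/4}\bE\Big[P^\omega\big(X_t=z,\ \Lambda_t\le|x|/4\big)\,f(\tau_{x+z}\sigma_t)\Big]+O(e^{-c|x|}).
\]
For large $|x|$, the two factors depend on sets of sites at distance at least $|x|/3\ge C_0t$. The second factor has mean zero. By \eqref{fsp}, each term is at most $\alpha(|x|/3)$ in modulus. \qed

\section{Proof of Theorem \ref{th:lln} (asymptotic velocity)}\label{s:lln}

Let $\omega_k=\tau_{X_k}\theta_k\omega$ and $\zeta_k=(\omega_k,X_k-X_{k-1})$. This is a Markov chain on a Polish space, and its transition kernel depends only on the first coordinate.

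\begin{Lemma}\label{l:erg}
Under $P_\nu$, the chain $(\zeta_k)_{k\ge1}$ is stationary and ergodic.
\end{Lemma}

\begin{proof}
Given $\cF_k$, the trajectory $\omega_k$ is distributed as the environment started from $\eta_k$. Hence $\omega_k$ has law $h(\sigma_0)\bP$ for all $k\ge0$, which gives stationarity.

The indicator of an invariant set is harmonic for the kernel. So it is a.s.\ a function $F$ of the first coordinate, and $F(\omega_1)=F(\omega_0)$ a.s. Restrict this identity to the event that there is no Poisson point in $(0,1]$. Since $h>0$, we get $F\circ\theta_1=F$, $\bP$--a.s. By Assumption \ref{a:gap}, $\bP$ is mixing under $\theta_1$. Thus $F$ is constant.
\end{proof}

We complete $\omega_0$ with an auxiliary second coordinate so that $(\zeta_k)_{k\ge0}$ is stationary. For the future of the chain, conditioning on $\zeta_0$ is the same as conditioning on $\omega$.

\subsection{Proof of Item (i)}
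The process $X_t-\int_0^tj(\eta_s)\,ds$ is a martingale, so $E_\nu X_1=v$. By Lemma \ref{l:erg} and Birkhoff's theorem, $X_n/n\to v$ holds $P_\nu$--a.s. The variables $\Lambda_{n+1}-\Lambda_n$ are i.i.d.\ and integrable, hence $o(n)$ a.s., which takes care of non--integer times. The measures $P_\nu$ and $P_\mu$ are equivalent.

\subsection{Proof of Item (ii)}
For small $w\in\mathbb C^d$, let $T_wf(\eta)=E_\eta[e^{w\cdot X_1}f(\eta_1)]$. This is the value at time one of the semigroup generated by $L+\sum_y(e^{w\cdot y}-1)r(y,\cdot)\tau_y$. So $T_w$ is analytic in $w$ as a bounded operator on $L^2(\mu)$.

By \eqref{mix}, $T_0$ has the simple eigenvalue $1$, and the rest of its spectrum lies in the disc of radius $e^{-\kappa_2}$. By analytic perturbation theory \cite[Chapter VII]{Ka}, for small $w$ we have
\[
\|T_w^n\|\le C\big(|\varrho(w)|^n+e^{-\kappa_2n/2}\big),\qquad \varrho(w)=1+w\cdot E_\nu X_1+O(|w|^2).
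\]
Hence $E_\mu e^{w\cdot(X_n-nv)}\le Ce^{C|w|^2n}$ for small real $w$. Apply Chernoff's bound with $w=\pm c\e e_i$.

\subsection{Proof of Item (iii)}
Every admissible $r_\e$ can serve as base point, so it suffices to expand around $\e=0$. Let $\nu_\e$ be the stationary state for $r_\e$, and set
\[
\hat L=\sum_y\hat r(y,\cdot)(\tau_y-I),\qquad \cR f=\int_0^\infty\big(T(t)f-\nu(f)\big)\,dt.
\]
Both operators are bounded on $L^2(\mu)$, the second by \eqref{mix}. The function $\cR f$ is in the domain of $L$, and $L\cR f=\nu(f)-f$.

By Theorem \ref{th:mix}, $\nu_\e$ is a continuous functional on $L^2(\mu)$. Its invariance gives $\nu_\e((L+\e\hat L)\cR f)=0$, that is, $\nu_\e(f)=\nu(f)+\e\,\nu_\e(\hat L\cR f)$. Iterating,
\[
\nu_\e(f)=\sum_{n\ge0}\e^n\,\nu\big((\hat L\cR)^nf\big)\qquad\text{for }|\e|\,\|\hat L\cR\|<1.
\]
Since $v(\e)=\nu_\e(j)+\e\,\nu_\e\big(\sum_yy\,\hat r(y,\cdot)\big)$, the claim follows. \qed

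\section{Proof of Theorem \ref{th:clt}}\label{s:clt}

We use two known facts about a stationary ergodic Markov chain $(\xi_k)_{k\ge0}$ on a Polish space.

\begin{itemize}
\item[(F1)] Let $H_k=H(\xi_{k-1},\xi_k)\in\R^d$ be square integrable, with $E[H_k|\xi_{k-1}]=0$. For almost every starting point, $n^{-1/2}\sum_{k\le nt}H_k$ converges in law to a Brownian motion with covariance $E[H_1H_1^{\mathsf T}]$. This is the functional central limit theorem for martingales, whose hypotheses hold almost surely by Birkhoff's theorem; see \cite[Chapter 4]{BI}.
\item[(F2)] \cite[Section 2.2]{CM}. Let $\Sigma_n=\sum_{k=1}^nF(\xi_k)$, with $F$ real, centred and square integrable. Assume that $\sum_nn^{-3/2}\|E[\Sigma_n|\xi_0]\|_2<\infty$. Then there are martingale differences $H_k$ as in (F1) such that, almost surely,
\[
\frac1n\,E\Big[\max_{m\le n}\Big|\Sigma_m-\sum_{k\le m}H_k\Big|^2\,\Big|\,\xi_0\Big]\longrightarrow0.
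\]
\end{itemize}

\subsection{Convergence}
The function $b(\eta)=E_\eta X_1-v$ is bounded and $\nu(b)=0$. By \eqref{mix}, the series $g=\sum_{k\ge0}T(k)b$ converges in every $L^p(\mu)$, $p<\infty$, and $g-T(1)g=b$. By \eqref{decouple} and H\"older's inequality,
\begin{equation}\label{gbound}
\sup_kE_\mu|g(\eta_k)|^p+\nu(|g|^p)<\infty\qquad\text{for all }p<\infty.
\end{equation}
Therefore
\begin{equation}\label{mart}
M_n:=X_n-nv+g(\eta_n)-g(\eta_0)
\end{equation}
is a square integrable $(\cF_n)$--martingale, under both $P_\mu$ and $P_\nu$. Put $D=E_\nu[M_1M_1^{\mathsf T}]$.

Apply (F1) to the chain $(\eta_k,X_k-X_{k-1})$, which is ergodic by Lemma \ref{l:erg}. This gives the invariance principle for $M$ under $P_\eta$, for $\nu$--a.e.\ and hence for $\mu$--a.e.\ $\eta$. By the Borel--Cantelli lemma, both $g(\eta_n)$ and $\Lambda_{n+1}-\Lambda_n$ are a.s.\ $o(\sqrt n)$. So \eqref{resc} has the same limit.

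\subsection{The kernel of $D$}
Suppose that $e\in\R^d$ is orthogonal to all $y$ with $\mu(r(y,\cdot))>0$. Then $e\cdot X_t=0$ a.s., so $De=0$.

Conversely, suppose that $De=0$. Then $e\cdot M_1=0$ holds $P_\nu$--a.s., hence $P_\mu$--a.s. On the event that there is no Poisson point in $(0,1]$, this reads
\[
e\cdot g(\sigma_1)-e\cdot g(\sigma_0)=e\cdot v\qquad\bP\text{--a.s.}
\]
Taking expectations gives $e\cdot v=0$. Conditioning on $\sigma_0$ then gives $S(1)(e\cdot g)=e\cdot g$, so $e\cdot g$ is constant by Assumption \ref{a:gap}. By \eqref{mart}, $e\cdot X_1=0$ a.s. On the other hand, considering the event of exactly one Poisson point in $(0,1]$, we have $P_\mu(X_1=y)\ge e^{-\lambda}\mu(r(y,\cdot))$. This proves \eqref{ker}. \qed

\section{Proof of Theorem \ref{th:quenched}}\label{s:quenched}

We show that there is $\delta>0$ such that, for each unit vector $e$,
\begin{equation}\label{goal}
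E_\nu\big[(E^\omega[e\cdot M_n])^2\big]\le Cn^{1-\delta}.
\end{equation}
This implies the theorem, as follows. By \eqref{gbound} and \eqref{mart}, the same bound holds with $X_n-nv$ in place of $M_n$. So (F2) applies to the chain $(\zeta_k)$ and to each coordinate of $X_n-nv$. Together with (F1), it gives the invariance principle under $P^\omega$ for $h(\sigma_0)\bP$--a.e.\ $\omega$, hence for $\bP$--a.e.\ $\omega$. Non--integer times are handled as in Section \ref{s:clt}. The limiting covariance is deterministic, and integrating over $\omega$ shows that it equals $D$.

If $e\cdot De=0$, then $e\cdot M_n=0$ and \eqref{goal} is trivial. We therefore assume $e\cdot De>0$. \emph{In the rest of this section, $M$, $g$ and $v$ denote the components along $e$.}

Let $X'$ be a second walk started at $0$ in the same environment, built from an independent Poisson process. Define $\eta'$ and $M'$ accordingly, and set $Z=X'-X$. The filtration $(\cF_t)$ now includes both Poisson processes; $M$ and $M'$ remain martingales. The left side of \eqref{goal} equals $E_\nu[M_nM'_n]$.

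The pair $(X,X')$ is a process on $\Z^{2d}$ of the type considered in Section \ref{s:general}. By \eqref{decouple} and translation invariance,
\begin{equation}\label{pair}
\sup_{t\ge0}E_\nu|F(\eta_t,Z_t)|\le C\sup_z\|F(\cdot,z)\|_2.
\end{equation}

\subsection{Occupation times of the difference of two walks}

\begin{Lemma}\label{l:occ}
For all $n\ge1$ and $z\in\Z^d$, $\ \sum_{k<n}P_\nu(Z_k=z)\le Cn^{3/4}$.
\end{Lemma}

\begin{proof}
Consider the martingale
\[
N_k=M'_k-M_k-e\cdot z=e\cdot(Z_k-z)+g(\eta'_k)-g(\eta_k).
\]
It satisfies $E_\nu(N_{k+m}-N_k)^2\le Cm$.

$\bullet$ {\bf Step 1: the increments of $N$ are non--degenerate.} Let $\psi(x)=\min(x^2,1)$ and $\chi(\eta)=\frac14E_\eta\psi(M_1-M'_1)$. We claim that $\nu(\chi)>0$.

Otherwise $M_1=M'_1$ a.s. These variables are i.i.d.\ given $\omega$, so $M_1$ is a.s.\ a function of $\omega$. Evaluating it on the event of no Poisson point, we get $M_1=g(\sigma_1)-g(\sigma_0)-v$ a.s. The martingale property then gives $S(1)g-g=v$. Integrating against $\mu$ yields $v=0$, and so $g$ is constant. Hence $M_1=0$, which contradicts $e\cdot De>0$.

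Let $\Delta$ and $\Delta'$ be the increments of $M$ and $M'$ over $[k,k+1]$. Let $\tilde\Delta$ be obtained from $\Delta$ by resampling the Poisson points of $X$ in $(k,k+1]$. Given $\cF_k$, the pairs $(\Delta,\Delta')$ and $(\tilde\Delta,\Delta')$ have the same law. Moreover, $\psi(\Delta-\tilde\Delta)\le2\psi(\Delta'-\Delta)+2\psi(\Delta'-\tilde\Delta)$. Therefore
\begin{equation}\label{nondeg}
E_\nu[\psi(N_{k+1}-N_k)\,|\,\cF_k]\ge\tfrac14E_\nu[\psi(\Delta-\tilde\Delta)\,|\,\cF_k]=\chi(\eta_k).
\end{equation}

$\bullet$ {\bf Step 2: a Tanaka--type bound.} Let $\ell=\lceil n^{1/4}\rceil$ and $\Phi(x)=\sqrt{\ell^2+x^2}$. This function is convex and $1$--Lipschitz, and $\Phi''\ge1/(12\ell)$ on $[-2\ell,2\ell]$. Thus, for all real $x,w$,
\[
\Phi(x+w)-\Phi(x)-\Phi'(x)w\ge\frac{\psi(w)}{24\ell}\,\one\{|x|\le\ell\}.
\]
Take $x=N_k$ and $w=N_{k+1}-N_k$, and sum over $k$. By \eqref{nondeg},
\begin{equation}\label{tanaka}
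\sum_{k<n+\ell}E_\nu\big[\chi(\eta_k)\one\{|N_k|\le\ell\}\big]\le24\ell\,E_\nu|N_{n+\ell}-N_0|\le Cn^{3/4}.
\end{equation}

$\bullet$ {\bf Step 3: removing the weight $\chi$.} By \eqref{mix} and $h\in L^2(\mu)$, we have $\nu(|T(\ell)\chi-\nu(\chi)|)\le C/\ell$. By Chebyshev's inequality, $P_\nu(|N_{k+\ell}-N_k|>\ell/2)\le C/\ell$. The Markov property at time $k$ then gives
\begin{align*}
\nu(\chi)\,P_\nu(|N_k|\le\ell/2)&\le E_\nu\big[\chi(\eta_{k+\ell})\one\{|N_k|\le\ell/2\}\big]+C/\ell\\
&\le E_\nu\big[\chi(\eta_{k+\ell})\one\{|N_{k+\ell}|\le\ell\}\big]+C/\ell.
\end{align*}
Finally, \eqref{gbound} gives $P_\nu(Z_k=z)\le P_\nu(|N_k|\le\ell/2)+C/\ell^2$. Sum over $k<n$ and use \eqref{tanaka}. No constant depends on $z$.
\end{proof}

\subsection{Covariance of two distant walks}
Fix an integer $s\ge2$. Let $U(\omega)=E^\omega M_{s^2}$, and define $c_z$ by
\[
c_z(\sigma_0)=\bE[\,U\,\tau_zU\,|\,\sigma_0].
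\]

\begin{Lemma}\label{l:cov}
We have $\|c_z\|_4\le Cs^2$ for all $z$. There is a set $\cB\subset\Z^d$ with $|\cB|\le s^{2+4A}$ such that $\|c_z\|_2\le Cs^{3/2}$ for all $z\notin\cB$. The constants do not depend on $s$.
\end{Lemma}

\begin{proof}
We work under $\bP$. The variables $V_k=E^\omega[M_k-M_{k-1}]$ are martingale differences for the natural filtration of the environment, and so are their translates. Since $|E^\omega[X_k-X_{k-1}]|\le m_1$, Jensen's inequality and \eqref{gbound} give $\sup_k\|V_k\|_p<\infty$ for all $p<\infty$.

For $1\le i\le s$ put $U_i=\sum_{(i-1)s<k\le is}V_k$, so that $U=\sum_iU_i$. Burkholder's inequality gives $\|U_i\|_p\le C_p\sqrt s$ and $\|U\|_p\le C_ps$. In particular $\|c_z\|_4\le\|U\|_8^2\le Cs^2$. By orthogonality of martingale differences,
\begin{equation}\label{cz}
c_z(\sigma_0)=\bE\Big[\sum_{i=1}^sU_i\,\tau_zU_i\,\Big|\,\sigma_0\Big].
\end{equation}

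We approximate $U_i$ by
\[
W_i=E^\omega\big[e\cdot(X_{is}-X_{(i-1)s})\,\one\{\Lambda_{s^2}\le s^4\}\big]-sv.
\]
Then $|W_i|\le2m_1s$. On the event $\{\Lambda_{s^2}\le s^4\}$, all positions and all proposed jumps up to time $s^2$ lie in $B(s^4)$. So $W_i$ is $\cG_{s^4}$--measurable, up to a null set. The truncation changes the quenched mean by at most $E\Lambda_{s^2}^2/s^4\le C$. With \eqref{gbound}, this gives $\|U_i-W_i\|_4\le C$. Consequently
\begin{equation}\label{UW}
\Big\|\sum_iU_i\,\tau_zU_i-\sum_iW_i\,\tau_zW_i\Big\|_2\le Cs^{3/2}.
\end{equation}
It also gives $\bE W_i^2\le Cs$, and $|\bE[W_iW_{i'}]|\le C\sqrt s$ for $i\ne i'$, because $\bE[U_iU_{i'}]=0$.

Apply Assumption \ref{a:space} with $u=s^4$ to each of the $s^2$ functions $W_iW_{i'}/(2m_1s)^2$. We obtain a set $\cB$ with at most $s^{2+4A}$ points, outside which
\[
|\Cov_{\bP}(W_iW_{i'},\tau_z(W_iW_{i'}))|\le(2m_1)^4\qquad\text{for all }i,i'.
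\]
For $z\notin\cB$ it follows that
\[
\bE\Big[\Big(\sum_iW_i\,\tau_zW_i\Big)^2\Big]\le\sum_{i,i'}\Big((\bE[W_iW_{i'}])^2+C\Big)\le Cs^3.
\]
Together with \eqref{cz} and \eqref{UW}, this proves the lemma.
\end{proof}

\subsection{Proof of \eqref{goal}}
Put $\beta=1/(32(1+A))$ and $s=\lceil n^\beta\rceil$, with $n$ large. Let $m=\lfloor n/s^2\rfloor$ and $t_i=is^2$. By orthogonality of martingale increments and the Markov property at the times $t_i$,
\[
E_\nu[M_nM'_n]=\sum_{i<m}E_\nu\big[c_{Z_{t_i}}(\eta_{t_i})\big]+O(s^2).
\]
By \eqref{pair} and Lemma \ref{l:cov}, the events $\{Z_{t_i}\notin\cB\}$ contribute at most $Cms^{3/2}\le Cn^{1-\beta/2}$ in total.

The same two results give $E_\nu[c_{Z_t}(\eta_t)^2]\le Cs^4$ for all $t$. By the Cauchy--Schwarz inequality and Lemma \ref{l:occ}, the events $\{Z_{t_i}\in\cB\}$ contribute at most
\[
Cs^2\Big(m\sum_{k<n}P_\nu(Z_k\in\cB)\Big)^{1/2}\le Cs^2\big(ns^{-2}\cdot s^{2+4A}\,n^{3/4}\big)^{1/2}=Cs^{2+2A}n^{7/8}\le Cn^{15/16}.
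\]
This proves \eqref{goal} with $\delta=\beta/2$, and hence Theorem \ref{th:quenched}. \qed

\appendix
\section{Miscellanea}\label{s:app}

\begin{proof}[Proof of Lemma \ref{l:space}]
(a) Every $z$ counted in Assumption \ref{a:space} satisfies $|z|^c\le Cu^{C+1}$. The number of such points is polynomial in $u$.

In cases (b) and (c) the rates are local. So a $\cG_u$--measurable $F$ depends only on the environment in $B((R+1)u)\times[0,u]$.

(b) Let $|z|\ge C_1u$ and $t=\delta|z|$, with $C_1$ large and $\delta$ small. Put $f(\sigma_0)=\bE[F|\sigma_0]$. By stationarity,
\[
\Cov_{\bP}(F,\tau_zF)=\bE\big[\Cov(F\circ\theta_t,\tau_zF\circ\theta_t\,|\,\sigma_0)\big]+\Cov_\mu\big(S(t)f,\tau_zS(t)f\big).
\]
The last term is at most $K^2e^{-2\gamma t}$ in modulus.

For the first term we use the graphical construction and the usual bound on chains of updates \cite{Li}. Given $\sigma_0$, outside an event of probability at most $Cu^de^{-c|z|}$, the two variables coincide with functions of the clocks in $B(|z|/3)$ and in $z+B(|z|/3)$ respectively. These two families of clocks are independent. So the first term is at most $Cu^de^{-c|z|}$ in modulus, and (a) holds.

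(c) Choose $u_0$ with $\alpha(u_0)\le1/3$. Let $G,G'$ be bounded and non--constant, depending on $I\times[0,t]$ and $I'\times[0,t]$. Assume that $I,I'$ are finite and at distance at least $\max(C_0t,u_0)$. We first show, by the argument of \cite{Br}, that their correlation coefficient $\varrho$ satisfies $|\varrho|\le1/2$.

Normalize $G$ and $G'$ to have mean zero and variance one. Fix $n$ and let the integer $w$ tend to infinity. By \eqref{fsp}, the mixed moments of the pairs $\tau_{iwe_1}(G,G')$, $1\le i\le n$, factorize in the limit. So these bounded pairs converge in law to independent copies of $(G,G')$. If $w_n$ grows fast enough, then
\[
n^{-1/2}\sum_{i=1}^n\tau_{iw_ne_1}(G,G')
\]
converges in law to a standard Gaussian pair with correlation $\varrho$. The two coordinates of this sum depend on sets at distance at least $\max(C_0t,u_0)$. Applying \eqref{fsp} to their signs and letting $n\to\infty$, we get $\frac2\pi|\arcsin\varrho|\le\frac13$. That is, $|\varrho|\le1/2$.

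Now take $2^k$ points $z$ at mutual distance at least $C_1u$, where $C_1=2(R+1)+C_0+u_0$, and arbitrary signs $\e_z$. Split the points into two halves and use the bound on $\varrho$. By induction on $k$,
\[
\Var\Big(\sum_z\e_z\tau_zF\Big)\le3^k.
\]
Suppose that all these points satisfy $|\Cov_{\bP}(F,\tau_zF)|>1/u$, and let $\e_z$ be the sign of this covariance. Then
\[
2^k/u<\Cov_{\bP}\Big(F,\sum_z\e_z\tau_zF\Big)\le3^{k/2}.
\]
Since $(2/\sqrt3)^5>2$, this forces $2^k\le u^5$. So a $C_1u$--separated subset of the set in Assumption \ref{a:space} has at most $2u^5$ points. Taking a maximal such subset, we see that the whole set has at most $Cu^{d+5}$ points.
\end{proof}

\end{document}
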